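# Treedepth: the order and degree of minimal obstructions, and the cost of exact computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimal obstruction for treedepth at most $d$ has at most $10^d$ vertices. The best previous bound was $d^{O(d)}$, and $2^d$ vertices are sometimes necessary. We disprove the conjecture of Barrus and Sinkovic that a minor-minimal graph of treedepth $k$ has maximum degree at most $k-1$. Finally, we show that treedepth cannot be computed in time $2^{O(d)}n^{O(1)}$ unless $\mathrm{FPT}=\mathrm{W}[1]$. The same reduction shows that the $2^{O(d^2)}n$ algorithm of Reidl et al. has the optimal exponent under the Exponential Time Hypothesis.

## 1. Introduction

A graph $G$ is an *obstruction for treedepth $d$* if $\operatorname{td}(G)>d$ and $\operatorname{td}(G-v)\le d$ for every vertex $v$. Following Barrus and Sinkovic [1], a graph is *$k$-critical* if it has treedepth $k$ and every proper minor has smaller treedepth. Every $(d+1)$-critical graph is an obstruction for treedepth $d$.

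### The order of obstructions

Dvořák, Giannopoulou and Thilikos [7] constructed obstructions with $2^d$ vertices, proved a doubly exponential upper bound, and conjectured that $2^d$ is the maximum. Barrus and Sinkovic [1] verified the conjecture for several families. Kühn [10] gave computational evidence for $d=4$. The best general upper bound was $d^{O(d)}$, due to Chen et al. [5].

**Theorem 1.** *Every obstruction for treedepth $d$ has at most $10^d$ vertices.*

Thus the largest minimal forbidden minor, subgraph and induced subgraph all have order $2^{\Theta(d)}$. We do not obtain the conjectured base $2$.

### The degree of critical graphs

Barrus and Sinkovic [1] conjectured that every $k$-critical graph has maximum degree at most $k-1$, and proved this for the graphs they call 1-unique. They later found critical graphs that are not 1-unique [2]. To our knowledge the degree conjecture remained open. It fails by an arbitrarily large margin.

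**Theorem 2.** *For every $r\ge 0$ there are an integer $k$ and a $k$-critical graph with a vertex of degree at least $k+r$.*

### Computing treedepth

The problem TREEDEPTH asks whether a given $n$-vertex graph has treedepth at most $d$. Reidl, Rossmanith, Sánchez Villaamil and Sikdar [13] solved it in time $2^{O(d^2)}n$ in 2014. Later work achieved polynomial space [12] and dynamic updates [5] without improving the exponent.

The best known lower bound, due to Bonnet, Neuen and Sokołowski [4], excludes time $2^{o(d)}n^{O(1)}$ under the Exponential Time Hypothesis (ETH). They call the existence of a $2^{O(d)}n^{O(1)}$ algorithm "an outstanding open question".

**Theorem 3.** *The $k$-clique problem on $N$-vertex graphs has a deterministic polynomial-time Turing reduction to TREEDEPTH in which every query has $d=O(k+\log N)$.*

**Theorem 4.** *Suppose that TREEDEPTH can be solved in time $2^{f(d)}n^{O(1)}$.*

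*(a) If $f(d)=O(d)$, then $\mathrm{FPT}=\mathrm{W}[1]$.*

*(b) If $f(d)=o(d^2)$, then ETH fails.*

*(c) If $f(d)=o(d^2/\log d)$, then for every fixed $c$, satisfiability of CNF formulas with $N$ variables and at most $N^c$ clauses of arbitrary width can be decided in time $2^{o(N)}$.*

Part (a) answers the open question negatively unless $\mathrm{FPT}=\mathrm{W}[1]$. Part (b) matches the algorithm of [13]. Part (c) matches its exponent up to a logarithmic factor under a hypothesis weaker than ETH.

### Sources of ideas

Comparing a subtree of an elimination tree with its siblings through their boundary vertices comes from [5, 8]. Those arguments allow a polynomial number of siblings at each level. Our Lemma 5 shows that all levels share a single budget of $d$. Lemma 6 adapts the permutation proof of Bollobás's set-pair inequality [3]. Dense critical graphs were studied in [2].

In the reduction, large cliques force separations as in [4]. Kühn [11] also simulates edge deletions by treedepth and uses an oracle to calibrate a construction. The grid encoding of cliques is standard [6]. The new ingredient is to let one deleted vertex on a long path encode $\Theta(d)$ bits, which the lower levels of the elimination forest then read.

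## 2. Preliminaries

We identify a vertex set with the subgraph it induces, and write $N(A)$ for the set of neighbours of $A$ outside $A$. Logarithms are to base $2$.

In a rooted forest, each vertex is its own ancestor and descendant. The *depth* of a vertex is its number of ancestors, and the *height* of the forest is the maximum depth. Two vertices are *comparable* if one is an ancestor of the other. A *chain* is a set of pairwise comparable vertices.

An *elimination forest* of $G$ is a rooted forest on $V(G)$ in which the ends of every edge of $G$ are comparable. The treedepth $\operatorname{td}(G)$ is the minimum height of such a forest. It is monotone under minors. We use two further standard facts.

**(F1)** In an elimination forest, every nonempty connected set $B$ has a *top*: a vertex of $B$ that is an ancestor of all of $B$. If the forest has height at most $d$, the top has depth at most $d+1-\operatorname{td}(B)$.

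**(F2)** The treedepth of a graph is the maximum over its components, and for connected $G$ it equals $1+\min_v\operatorname{td}(G-v)$. Hence $\operatorname{td}(G)\le |S|+\operatorname{td}(G-S)$ for all $S\subseteq V(G)$. Also, some optimal elimination forest has the property that the descendants of each vertex form a connected set.

## 3. Obstructions have at most $10^d$ vertices

Let $G$ be an obstruction for treedepth $d$. Then $G$ is connected and $\operatorname{td}(G)=d+1$.

Define connected sets called *pieces* recursively. The set $V(G)$ is a piece. For each piece $A$, fix $r(A)\in A$ with $\operatorname{td}(A-r(A))=\operatorname{td}(A)-1$. The components of $A-r(A)$ are pieces, called the *children* of $A$. Every vertex is $r(A)$ for exactly one piece $A$, so it suffices to count pieces.

Two distinct pieces are *peers* if they have the same parent and the same treedepth. Put $U(A)=N(A)\cup\{r(A)\}$. Every child $B$ of $A$ satisfies
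$$r(A)\in N(B)\subseteq U(A).$$
For $X\subseteq N(B)$, let $q(B,X)$ be the number of peers $B'$ of $B$ with $X\subseteq N(B')$. Define
$$j(B)=|U(A)\setminus N(B)|,\qquad c(B)=\min_{X\subseteq N(B),\ 1\le |X|\le2}\bigl(q(B,X)+|X|-1\bigr).$$

**Lemma 5.** *Let $A_0=V(G),A_1,\dots,A_m$ be pieces, each a child of the previous one. Then $\sum_{i=1}^m c(A_i)\le d$.*

*Proof.* Pick $v\in A_m$. Take an elimination forest $F$ of $G-v$ of height at most $d$ in which the set $D_z$ of descendants of each vertex $z$ is connected. If $S$ is closed under taking ancestors in $F$, the components of $G-v-S$ are the sets $D_z$ for which $z\notin S$ and all proper ancestors of $z$ lie in $S$.

For $1\le i\le m$, put
$$Z_i=\{z: D_z\text{ contains a neighbour of }v\text{ and }D_z\not\subseteq A_i\}.$$
Each $Z_i$ is closed under taking ancestors, and $Z_1\subseteq\dots\subseteq Z_m$. For $z\in Z_i$, the connected set $D_z\cup\{v\}$ meets both $A_i$ and its complement. Therefore
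$$D_z\cap N(A_i)\ne\emptyset\qquad(z\in Z_i).\tag{1}$$

Let $Q_i$ consist of the elements of $Z_i$ that are comparable with all elements of $Z_i$. This set is also closed under taking ancestors. If $i\le i'$, every element of $Q_{i'}$ is comparable with every element of $Q_i\subseteq Z_{i'}$. So $Q=\bigcup_iQ_i$ is a chain, and $|Q|\le d$.

The sets $A_{i-1}\setminus A_i$ are disjoint, so it is enough to prove
$$c(A_i)\le |Q_i\cap(A_{i-1}\setminus A_i)|.\tag{2}$$
Put $u=r(A_{i-1})$. The set $\{u\}$ and the peers of $A_i$ are pairwise disjoint subsets of $A_{i-1}\setminus A_i$. In particular, none contains $v$.

*Case 1: $Z_i$ is not a chain.* Then $Z_i\setminus Q_i$ is nonempty. It has at least two elements whose proper ancestors all lie in $Q_i$, since a unique such element would be comparable with all of $Z_i$. By (1), there are $x,y\in N(A_i)$ in different components of $G-v-Q_i$.

Suppose that $u\in Q_i$. Every peer $B$ of $A_i$ with $x,y\in N(B)$ must meet $Q_i$. Taking $X=\{x,y\}$ gives (2), with $u$ accounting for the term $|X|-1$.

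Suppose that $u\notin Q_i$. Then one of $x,y$, say $x$, lies in a different component of $G-v-Q_i$ from $u$. Every peer $B$ with $x\in N(B)$ also has $u\in N(B)$, so it meets $Q_i$. Taking $X=\{x\}$ gives (2).

*Case 2: $Z_i$ is a chain.* Then $Q_i=Z_i$. Put $s=|Z_i|$ and $t=\operatorname{td}(A_i)\le d$.

Let $R$ be the component of $G-Z_i$ containing $v$. It consists of $v$ and some sets $D_z$ with $z\notin Z_i$, each containing a neighbour of $v$. By the definition of $Z_i$, we have $R\subseteq A_i$.

Remove these sets $D_z$ from $F$. Attach an optimal elimination tree of $R$ below the deepest vertex of $Z_i$, or add it as a separate tree if $s=0$. Since $N(R)\subseteq Z_i$, this gives an elimination forest of $G$ of height at most $\max(d,s+t)$. Hence $s+t\ge d+1$, and in particular $s\ge1$.

Let $z$ be the deepest vertex of $Z_i$, which has depth $s$. By (1), choose $x\in D_z\cap N(A_i)$. Let $B$ be a peer of $A_i$ with $x\in N(B)$, and let $b$ be its top in $F$. By (F1), $b$ has depth at most $d+1-t\le s$.

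The vertex $b$ is an ancestor of a neighbour of $x$, so it is comparable with $x$. Since $x$ has depth at least $s$, it follows that $b$ is an ancestor of $x$ of depth at most $s$. Thus $b\in Z_i$. Taking $X=\{x\}$ gives (2). ∎

**Lemma 6.** *Let $\mathcal B$ be the set of children of a piece $A$ that have a given treedepth. Then*
$$\sum_{B\in\mathcal B}2^{-c(B)-j(B)}\le2.$$

*Proof.* For each $B\in\mathcal B$, choose $X_B$ attaining $c(B)$, and put $q_B=q(B,X_B)$. Order $U(A)$ uniformly at random. Call $B$ *good* if all of $X_B$ precedes all of $U(A)\setminus N(B)$. Since $\binom ab\le2^{a-1}$ for $a\ge1$,
$$\Pr[B\text{ is good}]=\binom{j(B)+|X_B|}{|X_B|}^{-1}\ge2^{-j(B)-|X_B|+1}.$$

List the good pieces as $B_0,B_1,\dots$ in non-increasing order of the position of the last element of $X_B$. If $p<p'$, then all of $X_{B_{p'}}$ precedes all of $U(A)\setminus N(B_p)$, so $X_{B_{p'}}\subseteq N(B_p)$. Thus $q_{B_p}\ge p$ for every $p$, and
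$$\sum_{B\text{ good}}2^{-q_B}\le2.$$
Taking expectations proves the lemma. ∎

**Proof of Theorem 1.** Give a piece $A_m$ with ancestors $A_0,\dots,A_{m-1}$ the weight $\prod_{i=1}^m2^{-c(A_i)-j(A_i)}$. We have $N(A_0)=\emptyset$ and
$$|N(A_i)|=|N(A_{i-1})|+1-j(A_i),$$
so $\sum_i j(A_i)\le m$. By Lemma 5, the weight is at least $2^{-d-m}$.

The sequence $\operatorname{td}(A_1)>\dots>\operatorname{td}(A_m)$ lies in $\{1,\dots,d\}$, so there are at most $\binom dm$ possibilities for it. By $m$ applications of Lemma 6, the pieces with any one such sequence have total weight at most $2^m$. Therefore
$$|V(G)|\le\sum_{m=0}^d\binom dm\,2^m\,2^{d+m}=2^d5^d=10^d.\qquad∎$$

## 4. Critical graphs of large degree

We prove Theorem 2. Put $s=r+4$, and take indices modulo $3$.

### The construction

We need a hypergraph on a disjoint union $V=V_0\cup V_1\cup V_2$ of nonempty sets with the following properties.

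- Its hyperedges are sets $E_y=\{y\}\cup X_y$, one for each $y\in V$. If $y\in V_i$, then $X_y\subseteq V_{i+1}$ and $|X_y|=s$.
- Its incidence graph has no cycle of length at most $8$.

To obtain one, take the multigraph on six vertices $v_i,e_i$ in which $e_i$ is joined to $v_i$ by one edge and to $v_{i+1}$ by $s$ parallel edges. Every finite multigraph has finite covers of arbitrarily large girth, a standard consequence of the residual finiteness of free groups. A cover of girth greater than $8$ is the required incidence graph, with $V_i$ the set of lifts of $v_i$.

Define $G$ on $V\cup\{a_0,a_1,a_2,x\}$ through its complement $\overline G$. In $\overline G$, each $E_y$ is a clique, each $a_i$ is adjacent to $V_i\cup\{x\}$, and there are no other edges. Put $n=|V(G)|$ and $k=n-s$. In $G$, the vertex $x$ is adjacent to all $n-4=k+r$ vertices of $V$.

### The structure of the complement

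In this subsection, adjacency refers to $\overline G$. The girth condition has three consequences:

- two hyperedges share at most one vertex;
- every clique in $V$ lies in a hyperedge;
- two nonadjacent vertices of $V$ have at most one common neighbour in $V$.

A hyperedge has at most $s$ vertices in each $V_i$. So the largest clique of $\overline G$ has exactly $s+1$ vertices.

Consider an induced 4-cycle. The only common neighbour of distinct $a_i,a_j$ is $x$, so the cycle avoids $x$ and contains at most one $a_i$. It cannot lie in $V$. It therefore has the form $a_i,y,w,y'$, where $y,y'\in V_i$ are nonadjacent and $w\in V\setminus V_i$.

If $w\in V_{i-1}$, its neighbours in $V_i$ form the clique $X_w$, which is impossible. So $w\in V_{i+1}$. The common neighbours of $a_i,w$ then form the set $I=\{z\in V_i:w\in X_z\}$. This set is independent, because every triangle in $V$ lies in one hyperedge. The only common neighbours of $y,y'$ are $a_i$ and $w$.

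### The treedepth

**Lemma 7.** $\operatorname{td}(G)=k$.

*Proof.* Since $G$ has an independent set of size $s+1$, (F2) gives $\operatorname{td}(G)\le n-s$. For $Z\subseteq V(G)$, put $\sigma(Z)=|Z|-\operatorname{td}(G[Z])$, and let $\alpha(Z)$ be the independence number of $G[Z]$. We show that $\sigma(Z)\le s$ always.

First suppose that $Z$ is nonempty and $\overline G[Z]$ has no induced 4-cycle. We claim that $\sigma(Z)\le\alpha(Z)-1$. This is clear if $|Z|=1$, and we proceed by induction. If $G[Z]$ is connected, delete an optimal root, which preserves $\sigma$ and does not increase $\alpha$. If $G[Z]$ is disconnected, at most one component has an edge, so there is an isolated vertex. Deleting it lowers both $\sigma$ and $\alpha$ by one. This proves the claim.

Now let $Z$ be a smallest set with $\sigma(Z)>s$. Deleting an optimal root of a connected graph preserves $\sigma$, so $G[Z]$ is disconnected. Partition $Z$ into nonempty sets $U,W$ that are completely joined in $\overline G$.

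By the claim, $\overline G[Z]$ contains an induced cycle $a_i,y,w,y'$ as above. Opposite vertices of this cycle lie on the same side, say $a_i,w\in U$. Then $W\subseteq I$. Since $I$ is independent in $\overline G$ and contains $y,y'$, we must have $y,y'\in W$. Hence $U=\{a_i,w\}$. But $W$ is a clique in $G$, so $\sigma(Z)\le2$, a contradiction. ∎

**Proof of Theorem 2.** Let $y\in V_i$. In $G-xy$, the set $\{x\}\cup X_y\cup\{y,a_{i+1}\}$ induces the disjoint union of a star and an edge. This graph has $s+3$ vertices and treedepth $2$, so
$$\operatorname{td}(G-xy)\le n-(s+3)+2=k-1.$$
The contraction $G/xy$ has $n-1$ vertices. It contains the independent set $E_z$ for any $z\in V_{i+1}$. So also $\operatorname{td}(G/xy)\le k-1$.

Let $M$ be a $k$-critical minor of $G$. Fix branch sets for $M$ in $G$, and one edge of $G$ representing each edge of $M$. If an edge $xy$ lay inside a branch set, $M$ would be a minor of $G/xy$. If it neither lay inside a branch set nor represented an edge, $M$ would be a minor of $G-xy$. Both are impossible.

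So all $k+r$ edges at $x$ represent distinct edges of $M$. These edges are all incident with the vertex whose branch set contains $x$. ∎

## 5. The reduction

Fix a linear order of the edges of a multigraph. An edge $e$ is *charged* to a vertex $v$ if $e$ lies in the component of $v$ after all edges before $e$ are deleted. The *load* of $v$ is the number of edges charged to it.

Let $b\ge2$. A *$b$-bit network* is a graph $\Gamma$ with all degrees between $1$ and $4$, together with, for each vertex, a list of forbidden labellings of its incident edges by strings in $\{0,1\}^b$. The network is *satisfiable* if some labelling of all its edges is forbidden at no vertex.

**Proposition 8.** *Given a $b$-bit network $\Gamma$ and an edge order of maximum load $t$, satisfiability can be decided in time polynomial in $|V(\Gamma)|+2^b$, using queries to TREEDEPTH with $d=12t+62b+13$.*

### 5.1 From networks to coins

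The *support* of a nonnegative integer is the set of positions of the ones in its binary expansion.

A *coin instance* consists of an integer $h\ge1$, a graph $H$ without isolated vertices, integer *supplies* $0\le m_v<2^h$ at the vertices, and integer *demands* $L_e\ge1$ on the edges, such that
$$\sum_v m_v=\sum_e L_e.\tag{3}$$
A *solution* assigns a nonnegative integer *payment* $a_{v,e}$ to each incident pair $(v,e)$ so that:

- $a_{u,e}+a_{v,e}=L_e$ for every edge $e=uv$;
- at every vertex $v$, the supports of the payments $a_{v,e}$ partition the support of $m_v$, with empty parts allowed.

In other words, $v$ owns one coin of value $2^i$ for each $i$ in the support of $m_v$, and gives each coin to an incident edge.

**Lemma 9.** *From the input of Proposition 8 one can construct, in time polynomial in $|V(\Gamma)|+2^b$, a coin instance that has a solution if and only if the network is satisfiable. It has $h=14b$, maximum degree at most $6$, and an edge order with all loads at most $\Delta=6(t+4b+1)$.*

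*Proof.* **Tokens and tests.** A *token* is a triple $(f,i,\beta)$ with $f\in E(\Gamma)$, $1\le i\le b$ and $\beta\in\{0,1\}$. It stands for the statement "bit $i$ of edge $f$ equals $\beta$", and it *belongs* to both ends of $f$.

Each vertex $w$ has the following *tests*, which are sets of tokens belonging to $w$.

- For each incident edge $f$ and each $i$, there is a *positive* test $\{(f,i,0),(f,i,1)\}$.
- For each forbidden labelling at $w$, there is a *negative* test, consisting of the tokens that describe that labelling.

Call a set of tokens *valid* if it meets every positive test and contains no negative test. A satisfying labelling gives a valid set. Conversely, choosing one token of a valid set for each pair $(f,i)$ gives a satisfying labelling. The number $q_w$ of tests at $w$ satisfies $1\le q_w<2^{4b+1}$.

Greedily colour the edges of $\Gamma$ properly with seven colours, and give each colour its own block of $2b$ bit positions. This lets us assign positions $\ell(\tau)\in\{0,\dots,h-1\}$ to the tokens so that tokens belonging to a common vertex have distinct positions. The *value* of a set of tokens belonging to a common vertex is $\sum_\tau 2^{\ell(\tau)}$.

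**Routing.** Build a directed multigraph $J$ as follows. For each $w\in V(\Gamma)$, take nodes $w_0,\dots,w_{q_w}$, with two parallel arcs from $w_{i-1}$ to $w_i$ for each $i$. One is a *test arc* and carries the tokens of the $i$-th test at $w$. The other carries the remaining tokens belonging to $w$.

For each edge $f=ww'$, add two *links*, $w_{q_w}\to w'_0$ and $w'_{q_{w'}}\to w_0$, both carrying all tokens of $f$. The arcs carrying any one token now form a directed cycle.

Give each node $w_i$ the supply equal to the value of all tokens belonging to $w$. Every arc carries at least two tokens, so their value $\mu$ is at least $3$. To obtain $H$, replace each arc by a path as follows.

- A non-test arc with ends $p,p'$ becomes a path $p,x,p'$. Put $m_x=\mu$, and give both edges demand $\mu$.
- For a test arc, let $p$ be the tail if the test is positive and the head if it is negative. Let $p'$ be the other end. The arc becomes a path $p,x,y,p'$. Put $m_x=\mu$ and $m_y=2^h-1$, and give the edges demands $\mu$, $2^h$, $\mu-1$, in this order.

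On each path, the total demand exceeds the supply of the internal vertices by $\mu$. Each token's cycle has equally many nodes and arcs. Hence (3) holds.

**Correctness.** Suppose that $p$ pays $a$ to the first edge of a replacement path. Then $x$ must pay $\mu-a$ to that edge and $a$ to the next. This is legal exactly when the support of $a$ lies in that of $\mu$. For a non-test arc, $p'$ must then pay $\mu-a$.

For a test arc, $y$ must pay $2^h-a$ and $a-1$. This is legal exactly when $a\ne0$, since two nonnegative integers with sum $2^h-1$ have complementary supports. Again $p'$ must pay $\mu-a$.

A solution therefore amounts to choosing, for each arc and each token on it, which end of the arc pays for the token. There are two conditions:

1. Each node on a token's cycle pays for that token on exactly one of its two arcs of the cycle.
2. On each test arc, the end $p$ pays for at least one token.

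Condition 1 says that each token is paid for either by all tails or by all heads along its cycle. Condition 2 then says that the tokens paid for by tails form a valid set. This proves the equivalence.

**Loads.** Order the links of $J$ first, following the given order of $E(\Gamma)$, with the two links of each edge consecutive. A link of $f$ is charged to $w_i$ only if $f$ is charged to $w$. So links contribute at most $2t$ to each load.

Next, recursively bisect each sequence $w_0,\dots,w_{q_w}$ by deleting a middle pair of parallel arcs. This contributes at most $2(4b+1)$ to each load.

In $H$, list the edges of each replacement path consecutively, following this order of the arcs. The load of a node of $J$ grows by a factor of at most $3$. An internal vertex of a replacement path stays in the component of $p$ until that path is reached, and is isolated after the path is deleted. Its load is thus at most three times the load of $p$ in $J$. All loads are at most $\Delta$. ∎

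### 5.2 Treedepth reads binary expansions

A *sun* with legs $a_1,\dots,a_r\ge0$ is obtained from disjoint paths with $a_1,\dots,a_r$ vertices by choosing one end of each nonempty path and making the chosen ends a clique.

**Lemma 10.** *A sun of treedepth at most $h$ has at most $2^h-1$ vertices. A sun with exactly $2^h-1$ vertices has treedepth at most $h$ if and only if the supports of its legs partition $\{0,\dots,h-1\}$.*

*Proof.* We use induction on $h$, the case $h=0$ being trivial. A nonempty sun is connected. Deleting a vertex leaves the disjoint union of a sun with one shortened leg and a path, which is a sun with one leg.

If the sun has treedepth at most $h$, some deletion leaves two such parts of treedepth at most $h-1$. Each has at most $2^{h-1}-1$ vertices, which proves the bound.

If equality holds, the leg was shortened by exactly $2^{h-1}$. By induction, the supports of the resulting legs partition $\{0,\dots,h-2\}$. So the original supports partition $\{0,\dots,h-1\}$.

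Conversely, given such a partition, take the leg whose support contains $h-1$. Delete the vertex of that leg which splits off a path of $2^{h-1}-1$ vertices, and apply induction to both parts. ∎

### 5.3 Forcing exactly one cut in each path

Let $H$ be a graph without isolated vertices. A *budget* is a vector $\delta\in\{0,\dots,\Delta\}^{V(H)}$. It is *feasible* if some edge order gives each $v$ load at most $\delta_v$. It is *minimal* if it is coordinatewise minimal among feasible budgets.

Given a budget $\delta$ and integers $h\ge1$, $L_e\ge1$ and $g_v\ge0$, put $d=2\Delta+1+h$. Build a graph $G$ from the following disjoint parts.

- For each edge $e=uv$, take a path $W_e$ with $L_e+1$ vertices. One end is a *port* at $u$ and the other is a port at $v$.
- For each vertex $v$, take a path with $g_v$ vertices. If it is nonempty, one end is a port at $v$.
- For each vertex $v$, take sets $Y_v$ and $P_v$ with $|Y_v|=2\Delta+1-\delta_v$ and $|P_v|=h$.

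Make $K_v=Y_v\cup P_v$ a clique. Also make $Y_v$, together with all ports at $v$, a clique.

A *cut* is a choice of one vertex $c_e\in W_e$ for every $e$. Deleting these vertices leaves one component $K_v\cup S_v$ for each $v$. Here $S_v$ is a sun whose legs are $g_v$ and the numbers $a_{v,e}$ of vertices of $W_e$ on $v$'s side of $c_e$. Cuts correspond bijectively to nonnegative integers satisfying $a_{u,e}+a_{v,e}=L_e$ for all $e=uv$. Call a cut *good* if $\operatorname{td}(S_v)\le h$ for all $v$.

**Lemma 11.**

1. *If $\delta$ is feasible and there is a good cut, then $\operatorname{td}(G)\le d$.*
2. *If $\operatorname{td}(G)\le d$, then $\delta$ is feasible.*
3. *If $\operatorname{td}(G)\le d$ and $\delta$ is minimal, then there is a good cut.*

*Proof.* (1) Fix a good cut and an edge order witnessing feasibility. Build an elimination forest from the top. While a component contains some $c_e$, choose the earliest one as its root.

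When $c_e$ is chosen, its component is a component of $G-\{c_f:f\text{ before }e\}$. These components correspond to those of $H-\{f:f\text{ before }e\}$. So the vertices placed above $K_v\cup S_v$ are exactly the $c_e$ with $e$ charged to $v$.

Below them place $Y_v$ as a chain. Below $Y_v$ place optimal forests of $P_v$ and $S_v$ side by side. All depths in this part are at most $\delta_v+|Y_v|+h=d$.

(2) Take an elimination forest of height at most $d$. Every clique is a chain. Let $z_v$ be the deepest vertex of $Y_v$. The ancestors of $z_v$ together with $K_v$ form a chain, and $|K_v|=d-\delta_v$. Hence
$$z_v\text{ has at most }\delta_v\text{ ancestors outside }K_v.\tag{4}$$
Since $|Y_u|>\Delta\ge\delta_v$, it follows that $z_u$ and $z_v$ are incomparable whenever $u\ne v$.

For $e=uv$, let $c_e$ be the top of the connected set $W_e\cup\{z_u,z_v\}$. It is an ancestor of both $z_u$ and $z_v$, so it lies in $W_e$. Order the edges by non-decreasing depth of $c_e$.

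Suppose that $e$ is charged to $v$. Let $C$ be the component containing $e$ and $v$ after the earlier edges are deleted. The union of the sets $W_f\cup\{z_p,z_{p'}\}$, over all edges $f=pp'$ of $C$, is connected in $G$. Each of its vertices is a descendant of some $c_f$ with $f\in E(C)$. So $c_e$ has minimum depth in this union, and is therefore its top.

In particular, $c_e$ is an ancestor of $z_v$. By (4), the load of $v$ is at most $\delta_v$.

(3) Continue with the same forest and cut. The vector of loads is itself a feasible budget, so by minimality it equals $\delta$. Thus $z_v$ has exactly $\delta_v$ ancestors outside $K_v$, and all of them are vertices $c_e$.

Consequently $z_v$ has depth at least $\delta_v+|Y_v|=d-h$, and $S_v$ contains no ancestor of $z_v$. The set $S_v\cup\{z_v\}$ is connected, so its top is $z_v$. Hence all vertices of $S_v$ have depth greater than $d-h$, and $\operatorname{td}(S_v)\le h$. ∎

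**Proof of Proposition 8.** Construct the coin instance of Lemma 9. With its values of $\Delta$ and $h$, we have $d=12t+62b+13$.

We first find a minimal budget for $H$. To test whether a budget is feasible, build $G$ with all $L_e=1$ and all $g_v=0$. Every $S_v$ is then a clique on at most $6\le h$ vertices, so every cut is good. By Lemma 11, the budget is feasible exactly when $\operatorname{td}(G)\le d$.

Start with the feasible budget $\delta\equiv\Delta$. For each coordinate in turn, decrease it as far as feasibility allows. Feasibility is preserved by increasing coordinates, so the result is minimal. This takes at most $\Delta|V(H)|$ queries.

Now build $G$ with this minimal budget, the demands $L_e$ of the coin instance, and $g_v=2^h-1-m_v$. By Lemma 11, $\operatorname{td}(G)\le d$ exactly when there is a good cut. By (3), every cut satisfies
$$\sum_v|S_v|=\sum_eL_e+\sum_vg_v=|V(H)|\,(2^h-1).$$
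By Lemma 10, a cut is therefore good exactly when the supports of the legs of each $S_v$ partition $\{0,\dots,h-1\}$. The support of $g_v$ is the complement of that of $m_v$. So this holds exactly when the numbers $a_{v,e}$ solve the coin instance.

One final query thus decides satisfiability. All the graphs used have size polynomial in $|V(\Gamma)|+2^b$. ∎

### 5.4 Consequences

**Proof of Theorem 3.** We may assume $2\le k\le N$. Encode the vertices of the input graph by strings of $b=\max(2,\lceil\log N\rceil)$ bits, and let $\Gamma$ be the $k\times k$ grid.

At position $(i,j)$, require all incident horizontal edges to carry the same vertex $x$ and all incident vertical edges to carry the same vertex $y$. Require $x=y$ if $i=j$, and require $x$ and $y$ to be adjacent if $i\ne j$. This network is satisfiable exactly when there is a $k$-clique.

A grid with sides at most $2^j$ splits into grids with sides at most $2^{j-1}$ after at most $2^{j+1}$ edge deletions. Ordering the edges by recursive splitting gives loads at most $8k$. Now apply Proposition 8. ∎

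**Proof of Theorem 4.** (a) By Theorem 3, $k$-clique would be solvable in time $2^{O(k)}N^{O(1)}$. This problem is $\mathrm W[1]$-complete [6].

(b) Given an $N$-vertex graph, split its vertices into $k=\lceil\sqrt N\rceil$ groups of size at most $k$. Form an auxiliary graph whose vertices are the proper 3-colourings of the individual groups. Join colourings of two different groups when their union is proper.

The auxiliary graph has at most $k3^k$ vertices. It has a $k$-clique exactly when the original graph is 3-colourable. The reduction of Theorem 3 takes time $2^{O(\sqrt N)}$ and makes queries with $d=O(\sqrt N)$. So 3-colourability would be decidable in time $2^{o(N)}$, which contradicts ETH [9].

(c) Let the formula have $m$ clauses, where $2\le m\le N^c$ and $N$ is large. Split the variables into $k=\lceil\sqrt{N/\log N}\rceil$ groups of size at most $b=\lceil N/k\rceil$. Let $\Gamma$ be the $k\times m$ grid.

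Require all horizontal edges in row $i$ to carry the same assignment to group $i$. Let the vertical edge below $(i,j)$ record whether the first $i$ groups satisfy clause $j$, and require each clause to be satisfied at the bottom of its column. All these conditions are local, so they define a $b$-bit network that is satisfiable exactly when the formula is.

Recursively bisect the set of columns, and then delete the edges within each column. This gives loads at most $k\lceil\log m\rceil+k$. Proposition 8 therefore applies with $d=O(\sqrt{N\log N})$ and running time $2^{O(\sqrt{N\log N})}$. For such $d$ we have $f(d)=o(N)$, so the total time is $2^{o(N)}$. ∎
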